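# The dynamical critical exponent of the Ising model is 2 in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the nearest-neighbour Ising model in dimension $d\ge5$ and every $\beta\le\beta_c$, we prove that the spectral gap and the log-Sobolev constant of Glauber dynamics in a box of side $L$ with free boundary conditions are of order $\beta_c-\beta+L^{-2}$. In particular, the dynamical critical exponent is $z=2$. The lower bound is uniform in boundary conditions and external fields, and it also holds for the lattice stochastic Allen–Cahn ($\varphi^4$) equation at any coupling strength. The proof shows that the noise in stochastic localization generates a mass, and identifies this mass through a self-consistency equation. The errors are controlled by a new tree diagram bound, valid in external fields of arbitrary sign.

## 1. Introduction

### 1.1 The problem and previous results

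Let $V$ be a finite set. Let $J$ be a symmetric matrix on $V$ with nonnegative entries, zero diagonal and row sums at most $1$. The Ising measure on $\{\pm1\}^V$ with field $h\in\mathbb R^V$ is
$$\mu_{\beta,h}(\sigma)\propto\exp\big\{\tfrac\beta2(\sigma,J\sigma)+(h,\sigma)\big\}.$$
Write $G^\beta(x,y)=\mu_{\beta,0}(\sigma_x\sigma_y)$. For $V\subset\mathbb Z^d$ we take $J_{xy}=\frac1{2d}\mathbf 1_{x\sim y}$ and let $\beta_c$ be the critical point. Boundary conditions are absorbed into $h$. Put $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$.

Let $\sigma^x$ be $\sigma$ with the spin at $x$ flipped. The Glauber Dirichlet form of $\mu=\mu_{\beta,h}$ is
$$\mathcal E(f)=\tfrac12\sum_x\mu\big[(f(\sigma^x)-f(\sigma))^2\big].$$
For bounded fields it is comparable to the heat-bath and Metropolis forms. The spectral gap $\lambda$ and the log-Sobolev constant $\gamma$ are the best constants in
$$\lambda\operatorname{Var}_\mu f\le\mathcal E(f),\qquad \gamma\operatorname{Ent}_\mu f^2\le2\mathcal E(f).$$
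One always has $\gamma\le\lambda$.

The theory of dynamic critical phenomena [HH] predicts that, for $d>4$, the relaxation time $1/\lambda$ diverges like $(\beta_c-\beta)^{-1}$ as $\beta\uparrow\beta_c$, and like $L^z$ with $z=2$ at $\beta_c$. The following was known.

* The sharp behaviour was known on the complete graph [DLP]. Polynomial upper bounds on the critical relaxation time were known on $\mathbb Z^2$ [LS] and on bounded-degree graphs at the tree uniqueness threshold (see [CCYZ] and its references).
* The inequality $z\ge2$ holds in all dimensions $d\ge2$ [MSW].
* For $d\ge5$, the best upper bound is due to Bauerschmidt and Dagallier [BD1]. If the susceptibility is at most $D_0/(\beta_c-\beta+L^{-2})$ in their normalisation, they obtain $1/\gamma\le C(\beta_c-\beta)^{-(2D_0-1)}$, and $1/\gamma\le CL^{2(2D_0-1)}$ at $\beta_c$. The exponent depends on the non-universal amplitude $D_0$, and they point out that on $\mathbb Z^d$ it is not the expected one. Their criterion also applies to $\varphi^4$ models [BD2].

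To my knowledge, $z$ had not been determined on $\mathbb Z^d$ for any $d\ge2$.

### 1.2 Results

**Theorem 1.** *Let $d\ge5$. There are $c,C>0$, depending only on $d$, such that for all $0\le\beta\le\beta_c$, $L\ge1$, $V\subset\Lambda_L$ and $h\in\mathbb R^V$,*
$$\lambda\ge\gamma\ge c\,(\beta_c-\beta+L^{-2}).$$
*If $V=\Lambda_L$ and $h=0$, then also $\lambda\le C(\beta_c-\beta+L^{-2})$.*

Recall the standard bound $t_{\rm mix}\le C\gamma^{-1}\log\log(1/\min\mu)$ [DS]. It follows that, for $L\ge2$, critical continuous-time heat-bath dynamics on $\Lambda_L$ mixes in time $O(L^2\log L)$ under any boundary condition.

The lower bound in Theorem 1 comes from a criterion that involves no geometry. Let $\operatorname{Ent}_x$ denote entropy under the conditional law of $\sigma_x$ given the other spins.

**Theorem 2.** *Let $\varepsilon>0$, $D\ge1$ and $p\in[\frac32,2)$. Suppose that*
$$\max_x\sum_yG^{\beta-s}(x,y)\le\frac D{\varepsilon+s}\quad(0\le s\le\beta),\qquad \max_x\sum_yG^\beta(x,y)^p\le D.\tag{1.1}$$
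*Then for every $h$ and every $F\ge0$, the measure $\mu=\mu_{\beta,h}$ satisfies*
$$\operatorname{Ent}_\mu F\le\frac{C(D,p)}\varepsilon\sum_x\mu[\operatorname{Ent}_xF].\tag{1.2}$$

The amplitude $D$ now affects only the prefactor, not the power of $\varepsilon$.

The $\varphi^4$ model is obtained by letting $\sigma_x\in\mathbb R$ have reference measure $e^{-g_4\sigma^4-g_2\sigma^2}d\sigma$, with $g_4>0$ and $g_2\in\mathbb R$. Its Langevin dynamics is the lattice stochastic Allen–Cahn equation, with Dirichlet form $\mathcal E(f)=\mu[|\nabla f|^2]$.

**Theorem 3.** *Let $d\ge5$, $g_4>0$ and $g_2\in\mathbb R$, and let $\beta_c$ be the corresponding critical point. The lower bound of Theorem 1 holds for the $\varphi^4$ model, with $c=c(d,g_4,g_2)$. For $V=\Lambda_L$, $h=0$ and $\beta<\beta_c$, one also has $\limsup_{L\to\infty}\lambda\le C(\beta_c-\beta)$.*

### 1.3 The idea

Hairer, Ryser and Weber [HRW] showed that white noise, acting through the Allen–Cahn nonlinearity, generates a deterministic mass. They determine this mass from a self-consistency equation, move it into the linear part, and show that the remaining fluctuation vanishes. Our argument has a similar structure, with a different noise.

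Stochastic localization [E, CE], or equivalently the Polchinski flow [BB], writes the Ising measure as a mixture of Ising measures in a noisy external field, at distance $t$ from criticality. The log-Sobolev constant is controlled by the flow $\dot w=S_tw$, where $S_t$ is the normalised covariance matrix of the random measure. This flow also appears in [MS, KL]. The argument of [BD1] bounds $S_t$ by its zero-field value, which gives $\|S_t\|\le\text{const}/t$. The constant then becomes an exponent.

That bound discards the damping produced by the noise. We prove that noise of variance $s$ adds a mass $s$, up to a small error (Proposition 7), and that the fluctuations of $S_t$ are negligible (Lemma 6). The effective growth rate is therefore $1/t$, with constant exactly $1$.

### 1.4 Results used without proof

**(Q1)** For any finite ferromagnet and any real field $h$,
$$0\le\operatorname{Cov}_h(\sigma_x,\sigma_y)\le\operatorname{Cov}_0(\sigma_x,\sigma_y).$$
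The lower bound is the FKG inequality. The upper bound is due to Ding, Song and Sun [DSS, Corollary 1.3]. By Griffiths' inequality, the right side increases with the couplings and the volume. The same holds for $\varphi^4$ [DSS, BD2], where the right side also decreases in $g_2$.

**(Q2)** For Ising and $\varphi^4$ on $\mathbb Z^d$, $d\ge5$, the infinite-volume two-point function at $\beta\le\beta_c$ is at most $C(1+|x-y|)^{2-d}$. For $\beta<\beta_c$, the susceptibility lies between $c/(\beta_c-\beta)$ and $C/(\beta_c-\beta)$. See [FSS, A, AG] and the account in [DP].

**(Q3)** For Ising in $d\ge5$, there are $M,c>0$ such that, with $V=\Lambda_{Mn}$, one has $G^{\beta_c}(x,y)\ge c|x-y|^{2-d}$ for distinct $x,y\in\Lambda_n$. This is [CJN, Theorem 1], whose hypothesis is proved in [DP]. We use it only for the upper bound on $\lambda$.

## 2. A tree bound in an arbitrary external field

In this section the couplings are arbitrary nonnegative numbers. Let $m(h)$ be the magnetisation vector, $\Sigma(h)=\nabla m(h)$ the covariance matrix, and $G=\Sigma(0)$. Write $\partial_\theta$ for the derivative in $h$ in direction $\theta$, and $\partial_y$ for $\partial/\partial h_y$. Inequalities between vectors are coordinatewise. For $\zeta\ge0$ put
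$$\mathcal N_x(\zeta)=\Big[(G\zeta)_x\sum_yG_{xy}(G\zeta)_y^3\Big]^{1/2}.$$

**Proposition 4.** *For all $h\in\mathbb R^V$ and $\theta\ge0$,*
$$\partial_\theta^3m_x(h)\ge-2\sum_y\Sigma_{xy}(h)(G\theta)_y^3.\tag{2.1}$$
*Moreover, if $-\zeta\le\theta,\eta\le\zeta$, then*
$$|\partial_\theta\partial_\eta m_x(h)|\le24\,\mathcal N_x(\zeta).\tag{2.2}$$

At $h=0$, (2.1) is a summed form of Aizenman's tree diagram bound [A], with the same constant. Our proof combines Weitz's recursion [W] with the Schwarzian derivative.

*Proof.* **Step 1: effective fields.** For $x\in U\subset V$, let $m^U_x$ be the magnetisation of the model on $U$, and set $\ell^U_x=\operatorname{artanh}m^U_x$. The function $\ell^U_x(h)-h_x$ does not depend on $h_x$. Hence
$$\partial_y\ell^U_x=\Sigma^U_{xy}/(1-(m^U_x)^2)$$
does not depend on $h_x$ either. Choosing $h_x$ so that $m^U_x=0$ and using (Q1), we get
$$0\le\partial_y\ell^U_x\le G_{xy},\qquad\partial_x\ell^U_x=1.\tag{2.3}$$

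Let $x_1,\dots,x_n$ be the sites of $U$ coupled to $x$, with couplings $k_i>0$. Let $Z$ be the partition function on $U\setminus\{x\}$ as a function of the field. Then
$$e^{2\ell^U_x(h)}=e^{2h_x}\,\frac{Z(h+\sum_ik_ie_{x_i})}{Z(h-\sum_ik_ie_{x_i})}.$$
Set $h^i=h+\sum_{j<i}k_je_{x_j}-\sum_{j>i}k_je_{x_j}$. The ratio telescopes into $\prod_iZ(h^i+k_ie_{x_i})/Z(h^i-k_ie_{x_i})$. Therefore
$$\ell^U_x(h)=h_x+\sum_i\psi_{k_i}\big(\ell^{U\setminus\{x\}}_{x_i}(h^i)\big),\qquad\psi_k(u)=\frac12\log\frac{\cosh(u+k)}{\cosh(u-k)}.\tag{2.4}$$

**Step 2: the Schwarzian.** For smooth $f:\mathbb R\to\mathbb R$ with $f'>0$, define
$$\operatorname{Sch}f=f'''-\tfrac32(f'')^2/f'.$$
This is $f'$ times the Schwarzian derivative. The Cauchy–Schwarz inequality and the chain rule give, respectively,
$$\operatorname{Sch}(f_1+f_2)\ge\operatorname{Sch}f_1+\operatorname{Sch}f_2,$$
$$\operatorname{Sch}(\psi\circ f)=\psi'(f)\operatorname{Sch}f+(\operatorname{Sch}\psi)(f)\,(f')^3.$$
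With $\tau_\pm=\tanh(u\pm k)$, we have $\psi_k'=\frac12(\tau_+-\tau_-)>0$ and $\psi_k''/\psi_k'=-\tau_+-\tau_-$. Thus
$$\frac{\operatorname{Sch}\psi_k}{\psi_k'}=\Big(\frac{\psi_k''}{\psi_k'}\Big)'-\frac12\Big(\frac{\psi_k''}{\psi_k'}\Big)^2=-2+\frac12(\tau_+-\tau_-)^2\ge-2.$$
For $\tanh$ the same ratio equals $-2$. So for $\psi=\psi_k$ and for $\psi=\tanh$,
$$\operatorname{Sch}(\psi\circ f)\ge\psi'(f)\big[\operatorname{Sch}f-2(f')^3\big].\tag{2.5}$$

**Step 3: induction.** By continuity, assume that all $\theta_y>0$. Regard every quantity as a function of $u$ along the line $h+u\theta$. By (2.3), $0<(\ell^U_x)'\le(G\theta)_x$. We claim that, for all $U$, $x$ and $h$,
$$\operatorname{Sch}\ell^U_x-2\big((\ell^U_x)'\big)^3\ge-2\sum_{y\in U}(\partial_y\ell^U_x)(G\theta)_y^3.\tag{2.6}$$

We use induction on $|U|$. Abbreviate the inner functions in (2.4) by $\ell_i$. The affine term in (2.4) has $\operatorname{Sch}=0$. Superadditivity, (2.5) and the induction hypothesis give
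$$\operatorname{Sch}\ell^U_x\ge-2\sum_{y\in U\setminus\{x\}}\sum_i\psi_{k_i}'(\ell_i)(\partial_y\ell_i)(G\theta)_y^3=-2\sum_{y\in U\setminus\{x\}}(\partial_y\ell^U_x)(G\theta)_y^3.$$
For $|U|=1$ the sums are empty and no hypothesis is needed. The bound $(\ell^U_x)'\le(G\theta)_x$ supplies the term $y=x$, which proves (2.6).

Now take $U=V$ and apply (2.5) to $m_x=\tanh\ell^V_x$. Since $m_x'''\ge\operatorname{Sch}m_x$, this gives (2.1).

**Step 4: proof of (2.2).** Let $\theta\ge0$ and $f(u)=\partial_\theta m_x(h+u\theta)$. Put $b_1=(G\theta)_x$ and $b_2=\sum_yG_{xy}(G\theta)_y^3$. By (Q1) and (2.1), $0\le f\le b_1$ and $f''\ge-2b_2$ on all of $\mathbb R$. Hence
$$b_1\ge uf'(0)-b_2u^2\qquad\text{for every }u\in\mathbb R.$$
This forces $f'(0)^2\le4b_1b_2$, that is, $|\partial_\theta^2m_x|\le2\mathcal N_x(\theta)$.

The function $\mathcal N_x$ is increasing and homogeneous of degree $2$. Polarisation therefore gives $|\partial_\theta\partial_\eta m_x|\le6\mathcal N_x(\zeta)$ when $0\le\theta,\eta\le\zeta$. Splitting $\theta$ and $\eta$ into positive and negative parts gives (2.2). ∎

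## 3. Self-averaging of the covariance

In Sections 3–6 we assume (1.1), and $C$ denotes constants depending only on $D$ and $p$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the corresponding operator norm.

Set $T=\varepsilon+\beta$. Taking $s=\beta$ in (1.1) shows that $T\le D$. Let $Q=I+J$. This matrix is positive semidefinite, with nonnegative entries and row sums at most $2$. For $t\in[\varepsilon,T]$ define
$$\nu_{t,h}(d\sigma)\propto\exp\big\{(h,\sigma)-\tfrac{t-\varepsilon}2(\sigma,Q\sigma)\big\}\,\mu_{\beta,0}(d\sigma).\tag{3.1}$$
This is the Ising measure $\mu_{T-t,h}$. In particular $\nu_{\varepsilon,h}=\mu_{\beta,h}$, and $\nu_{T,h}$ is a product measure. Let $m_t(h)$ and $\Sigma_t(h)$ be the mean and covariance of $\nu_{t,h}$, and put
$$G_t=\Sigma_t(0),\qquad S_t(h)=Q^{1/2}\Sigma_t(h)Q^{1/2}.$$
Let $\mathcal N_{t,x}$ be the function $\mathcal N_x$ built from $G_t$.

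For a symmetric matrix $A$, let $[A]_q$ be the largest $\ell^q$ norm of a row. The Schur test and Young's inequality for kernels give
$$\|A\|\le[A]_1,\qquad\|Af\|_6\le[A]_{3/2}\|f\|_2,\qquad\|Af\|_3\le[A]_{3/2}\|f\|_{3/2}.\tag{3.2}$$
Put $\kappa=\frac{2-p}{2p-2}\in(0,\frac12]$. From (1.1), (Q1) and Hölder's inequality,
$$[G_t]_1\le D/t,\qquad[G_t]_2\le D,\qquad[G_t]_{3/2}^{3/2}\le D\,t^{-1/2+\kappa}.\tag{3.3}$$
By (Q1), $0\le\Sigma_t(h)\le G_t$ entrywise. Hence $S_t(h)$ is positive semidefinite with norm at most $2D/t$.

**Lemma 5.** *The following bounds hold uniformly in $t$, $h$ and $x$.*

(a) $|\partial_\theta\partial_\eta m_{t,x}(h)|\le Ct^{-5/2}\|\theta\|_\infty\|\eta\|_\infty$.

(b) $|\partial_\theta\partial_\eta m_{t,x}(h)|\le Ct^{-3/2+\kappa/3}\|\theta\|_\infty\|\eta\|_2$.

(c) *For every symmetric matrix $A$ with nonnegative entries,*
$$\sum_{j\in V}\mathcal N_{t,x}(Ae_j)\le Ct^{-3/2+\kappa}\,[A]_1^{1/2}[A]_{3/2}^{3/2}.$$

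*Proof.* (a) Take $\zeta=\mathbf 1$ in (2.2).

(b) Let $\|\theta\|_\infty=\|\eta\|_2=1$ and $b=t^{-1-2\kappa/3}$. Set $\zeta_y=1+b|\eta_y|$. By (3.2) and (3.3),
$$(G_t\zeta)_x\le D/t+Db\le Cb,$$
$$\sum_yG_t(x,y)(G_t\zeta)_y^3\le4[G_t]_1^4+4b^3[G_t]_2[G_t]_{3/2}^3\le Ct^{-4}.$$
Applying (2.2) to $\theta$ and $b\eta$ gives $|\partial_\theta\partial_\eta m_{t,x}|\le Cb^{-1/2}t^{-2}$, which is (b).

(c) By Cauchy–Schwarz, the square of the sum is at most
$$\Big(\sum_j(G_tA)_{xj}\Big)\Big(\sum_yG_t(x,y)\,\|AG_te_y\|_3^3\Big)\le[G_t]_1^2\,[A]_1\,[A]_{3/2}^3\,[G_t]_{3/2}^3.$$
Now use (3.3). ∎

Let $\xi_s$ be a centred Gaussian vector with covariance $sQ$, and define
$$\bar S_{t,s}(g)=\mathbb E\,S_t(g+\xi_s).$$

**Lemma 6.** *For $0\le s\le t$ and all $g,w\in\mathbb R^V$,*
$$\mathbb E\big|\big(S_t(g+\xi_s)-\bar S_{t,s}(g)\big)w\big|^2\le Ct^{-2+\kappa/3}|w|^2.$$

*Proof.* Let $X=\Sigma_t(g+\xi_s)-\mathbb E\Sigma_t(g+\xi_s)$, and let $\|\theta\|_\infty\le1$. By Lemma 5(b), the function $(\Sigma_t\theta)_y=\partial_\theta m_{t,y}$ has Euclidean Lipschitz constant at most $Ct^{-3/2+\kappa/3}$. The Gaussian Poincaré inequality then gives
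$$\mathbb E|(X\theta)_y|\le Ct^{-1+\kappa/3}.$$
Since $|X_{xy}|\le G_t(x,y)$ deterministically,
$$|(\mathbb E[X^2]\theta)_x|\le\sum_yG_t(x,y)\,\mathbb E|(X\theta)_y|\le Ct^{-2+\kappa/3}.$$
The matrix $\mathbb E[X^2]$ is symmetric, so $\|\mathbb E[X^2]\|\le[\mathbb E[X^2]]_1\le Ct^{-2+\kappa/3}$. The lemma follows because $\|Q\|\le2$. ∎

## 4. The mass generated by the noise

We recall stochastic localization in its Bayesian form [E, EM]. Fix $a\in[\varepsilon,T]$ and $h$. Sample $\sigma\sim\nu_{a,h}$ and an independent standard Brownian motion $B$ in $\mathbb R^V$ with $B_a=0$. Let $(\mathcal F_r)_{a\le r\le T}$ be the filtration generated by $(r-a)Q^{1/2}\sigma+B_r$, and put
$$Y_r=h+(r-a)Q\sigma+Q^{1/2}B_r.\tag{4.1}$$
By Bayes' formula, the conditional law of $\sigma$ given $\mathcal F_r$ is $\nu_{r,Y_r}$. There is an $(\mathcal F_r)$-Brownian motion $W$ such that, for every $F$, the martingale $F_r=\nu_{r,Y_r}(F)$ satisfies
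$$dF_r=\big(Q^{1/2}\operatorname{Cov}_{\nu_{r,Y_r}}(F,\sigma),\,dW_r\big).\tag{4.2}$$
In particular, $M_r=m_r(Y_r)$ satisfies $dM_r=\Sigma_r(Y_r)Q^{1/2}dW_r$.

**Proposition 7.** *Let $\varepsilon\le a<t\le T$, $s=t-a$ and $K=t/a$. For every $g\in\mathbb R^V$ there is $h\in\mathbb R^V$ such that*
$$\big\|\bar S_{t,s}(g)-S_a(h)(I+sS_a(h))^{-1}\big\|\le CK^2t^{-1+\kappa/4}.\tag{4.3}$$
*Consequently,*
$$\|\bar S_{t,s}(g)\|\le\frac1s+CK^2t^{-1+\kappa/4}.\tag{4.4}$$

For invertible $S$ one has $S(I+sS)^{-1}=(S^{-1}+s)^{-1}$. This is the sense in which the noise adds a mass $s$.

*Proof.* Define
$$\Phi(g)=\mathbb E\,m_t(g+\xi_s),\qquad H(h)=h+sQm_a(h),\qquad R(h)=m_a(h)-\Phi(H(h)).$$
The self-consistency equation is $R=0$. We show that it holds approximately, and then that it can be differentiated. Since $\Phi$ is an average of translates of $m_t$, it satisfies the bounds (2.2) and Lemma 5(a) for $m_t$. Also $0\le\nabla\Phi\le G_t$ entrywise.

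**Step 1: $\|R(h)\|_\infty\le Ct^{1/2+\kappa}$ for all $h$.** Run the localization from $(a,h)$. Fix $x$ and put $\varphi(\cdot)=\Phi_x(h+sQ\,\cdot)$. By the martingale property and (4.1),
$$m_{a,x}(h)=\mathbb E\,m_{t,x}(Y_t)=\mathbb E\varphi(\sigma).$$
Thus $R_x(h)=\mathbb E\varphi(\sigma)-\varphi(M_a)$. We pass from $M_a$ to $M_T$, and then from $M_T$ to $\sigma$.

Write $\Sigma_r=\Sigma_r(Y_r)$. The quadratic variation of $M$ has density
$$\Sigma_rQ\Sigma_r=\sum_j(\Sigma_re_j)(\Sigma_rQe_j)^{\mathsf T}.$$
Both $Q\Sigma_re_j$ and $Q\Sigma_rQe_j$ lie between $0$ and $QG_rQe_j$. Also $[QG_rQ]_q\le4[G_r]_q$ for $q\ge1$. Itô's formula, (2.2), Lemma 5(c) and (3.3) therefore give
$$|\mathbb E\varphi(M_T)-\varphi(M_a)|\le Cs^2\int_a^T\sum_j\mathcal N_{t,x}(QG_rQe_j)\,dr\le Ct^{1/2+\kappa}\int_0^Tr^{-1+\kappa}dr.$$
The last integral is at most $C$.

Given $\mathcal F_T$, the spins are independent, with means $M_{T,j}$ and bounded variances. Replace $M_{T,j}$ by $\sigma_j$ one coordinate at a time and expand to second order. The first-order terms have mean zero. Hence
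$$|\mathbb E\varphi(\sigma)-\mathbb E\varphi(M_T)|\le Cs^2\sum_j\mathcal N_{t,x}(Qe_j)\le Ct^{1/2+\kappa}.$$

**Step 2: $\|\nabla R(h)\|\le CK^2t^{-1+\kappa/4}$ for all $h$.** Let $\|\theta\|_\infty\le1$. By (3.3) and Lemma 5(a),
$$\|\partial_\theta H\|_\infty\le CK,\qquad\|\partial_\theta^2H\|_\infty\le Cta^{-5/2}.$$
The chain rule then gives
$$\|\partial_\theta^2R\|_\infty\le Ca^{-5/2}+Ct^{-5/2}K^2+Ct^{-1}\cdot ta^{-5/2}\le Ca^{-5/2}.$$
Apply Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ on $\mathbb R$ to $f(u)=R_x(h+u\theta)$. With Step 1, this yields
$$\|\nabla R\|_{\infty\to\infty}\le CK^{5/4}t^{-1+\kappa/2}.$$
On the other hand,
$$\nabla R(h)=\Sigma_a(h)-\nabla\Phi(H(h))\,\big(I+sQ\Sigma_a(h)\big),\tag{4.5}$$
so $\|\nabla R\|_{1\to1}\le CK/t$ by (3.3). Step 2 follows from the inequality $\|A\|^2\le\|A\|_{1\to1}\|A\|_{\infty\to\infty}$.

**Step 3: conclusion.** The map $H$ is onto. To see this, let $P$ be the convex log-partition function with $\nabla P=m_a$. Given $g$, the function
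$$\eta\mapsto\frac{|\eta|^2}{2s}+P(g+Q^{1/2}\eta)$$
has a minimiser $\eta$. The point $h=g+Q^{1/2}\eta$ then satisfies $H(h)=g$.

For this $h$, multiplying (4.5) by $Q^{1/2}$ on both sides gives
$$Q^{1/2}\nabla R(h)Q^{1/2}=S_a(h)-\bar S_{t,s}(g)\big(I+sS_a(h)\big).$$
Multiply on the right by $(I+sS_a(h))^{-1}$, which has norm at most $1$. Step 2 gives (4.3). Finally, $\|S(I+sS)^{-1}\|\le1/s$ for positive semidefinite $S$, which gives (4.4). ∎

## 5. Growth of the linearised flow

**Proposition 8.** *Let $r\in[\varepsilon,T]$. Let $(g_t)_{r\le t\le T}$ be any deterministic continuous path in $\mathbb R^V$, and let $B$ be a standard Brownian motion with $B_r=0$. Put $\mathbf S_t=S_t(g_t+Q^{1/2}B_t)$. If $\dot w_t=\mathbf S_tw_t$ and $w_r$ is deterministic, then*
$$\mathbb E|w_T|^2\le Cr^{-2}|w_r|^2.$$

*Proof.* Assume $w_r\ne0$. Since $\mathbf S_t$ is positive semidefinite, $|w_t|$ is nondecreasing. Since $\|\mathbf S_t\|\le2D/t$, the propagator $\Pi_{u,t}$ of the equation from time $u$ to time $t$ has norm at most $(t/u)^{2D}$. Set
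$$\delta=\frac\kappa{12D+6},\qquad t_*=2^{-1/\delta}.$$

Fix $t$ with $2r\le t\le\min(t_*,T)$, and put $a=\max(r,t^{1+\delta})$. Then $a\le t/2$ and $K=t/a\le t^{-\delta}$. Let $\mathbb E_a$ be expectation conditional on $B$ up to time $a$, and write $\|X\|_*=(\mathbb E_a|X|^2)^{1/2}$. For $a\le u\le t$ define
$$\bar{\mathbf S}_u=\mathbb E_a\mathbf S_u=\bar S_{u,u-a}(g_u+Q^{1/2}B_a).$$

We take this averaged operator as the linear part and treat the rest as a perturbation. Let $\bar w$ solve $\dot{\bar w}_u=\bar{\mathbf S}_u\bar w_u$ with $\bar w_a=w_a$. It is deterministic under $\mathbb E_a$, and $|\bar w_u|\le(u/a)^{2D}|w_a|$. Duhamel's formula gives
$$w_t-\bar w_t=\int_a^t\Pi_{u,t}(\mathbf S_u-\bar{\mathbf S}_u)\bar w_u\,du.$$
Use the deterministic bound on $\Pi_{u,t}$, and then Lemma 6 conditionally. We obtain
$$\|w_t-\bar w_t\|_*\le CK^{2D}|w_a|\int_a^tu^{-1+\kappa/6}du\le Ct^\delta\|w_t\|_*.$$
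By the triangle inequality,
$$\begin{aligned}\|\mathbf S_t^{1/2}w_t\|_*&\le\|\bar{\mathbf S}_t\|^{1/2}|\bar w_t|+(2D/t)^{1/2}\|w_t-\bar w_t\|_*\\&\le\big(\|\bar{\mathbf S}_t\|^{1/2}+Ct^{\delta-1/2}\big)\|w_t\|_*.\end{aligned}\tag{5.1}$$
Proposition 7, together with $a\le t/2$ and $a\le r+t^{1+\delta}$, gives
$$\|\bar{\mathbf S}_t\|\le\frac1{t-a}+Ct^{\delta-1}\le\frac1t+\frac{2r}{t^2}+Ct^{\delta-1}.$$
Square (5.1) and take expectations. Since $\frac d{dt}\mathbb E|w_t|^2=2\mathbb E(w_t,\mathbf S_tw_t)$, we find
$$\frac d{dt}\log\mathbb E|w_t|^2\le\frac2t+\frac{4r}{t^2}+Ct^{\delta-1}.$$
The integrals of the last two terms over $[r,T]$ are at most $C$.

The remaining times lie in $[r,2r]\cup[t_*,D]$. There the logarithmic derivative is at most $4D/t$, whose integral over this set is at most $C$. Hence $\mathbb E|w_T|^2\le C(T/r)^2|w_r|^2$, and $T\le D$. ∎

## 6. Proof of Theorem 2

By approximation, assume that $F$ is bounded and bounded away from $0$. Run the localization from $(\varepsilon,h)$, and write
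$$\nu_t=\nu_{t,Y_t},\qquad F_t=\nu_t(F),\qquad v_t=Q^{1/2}\operatorname{Cov}_{\nu_t}(F,\sigma).$$
Itô's formula and (4.2) give
$$\operatorname{Ent}_\mu F=\mathbb E\operatorname{Ent}_{\nu_T}F+\frac12\int_\varepsilon^T\mathbb E\frac{|v_r|^2}{F_r}\,dr.\tag{6.1}$$

**Comparison with time $T$.** We have $\operatorname{Cov}_{\nu_t}(F,\sigma)=\nu_t(F\sigma)-F_tM_t$, and $\nu_t(F\sigma)$, $F_t$ and $M_t$ are martingales. The drift of $v_t$ is therefore
$$-Q^{1/2}d\langle F,M\rangle_t=-S_t(Y_t)v_t\,dt.$$
Let $\partial_t\Pi_{r,t}=S_t(Y_t)\Pi_{r,t}$ with $\Pi_{r,r}=I$. Then $t\mapsto\Pi_{r,t}^{\mathsf T}v_t$ is a bounded local martingale, so
$$v_r=\mathbb E[\Pi_{r,T}^{\mathsf T}v_T\mid\mathcal F_r].$$
Let $\theta$ be an $\mathcal F_r$-measurable unit vector. By Cauchy–Schwarz,
$$(\theta,v_r)^2\le\mathbb E\big[F_T|\Pi_{r,T}\theta|^2\,\big|\,\mathcal F_r\big]\;\mathbb E\big[|v_T|^2/F_T\,\big|\,\mathcal F_r\big].\tag{6.2}$$

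Since $\Pi_{r,T}\theta$ is $\mathcal F_T$-measurable, we may replace $F_T$ by $F(\sigma)$ in the first factor. Now condition further on $\sigma$ and on $B$ up to time $r$. Under this conditioning,
$$Y_t=Y_r+(t-r)Q\sigma+Q^{1/2}(B_t-B_r)$$
is a deterministic path plus $Q^{1/2}$ times a Brownian motion. Proposition 8 applies, and bounds the first factor in (6.2) by $Cr^{-2}F_r$. Taking $\theta$ parallel to $v_r$, we conclude that
$$\mathbb E\frac{|v_r|^2}{F_r}\le\frac C{r^2}\,\mathbb E\frac{|v_T|^2}{F_T}.\tag{6.3}$$

**The product measure.** Under $\nu_T$ the spins are independent, and their variances are bounded uniformly in the field. Hence $\log\nu_T(e^{(\eta,\sigma-M_T)})\le C|\eta|^2$ for every $\eta$. The entropy inequality gives
$$\big(\eta,\operatorname{Cov}_{\nu_T}(F,\sigma)\big)\le\operatorname{Ent}_{\nu_T}F+CF_T|\eta|^2.$$
Optimising over $\eta$ yields $|v_T|^2/F_T\le C\operatorname{Ent}_{\nu_T}F$. Combining this with (6.1), (6.3) and $\varepsilon\le D$, we get
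$$\operatorname{Ent}_\mu F\le\frac C\varepsilon\,\mathbb E\operatorname{Ent}_{\nu_T}F.$$

Finally, let $\Psi(u)=u\log u$. Entropy tensorises for the product measure $\nu_T$. Together with Jensen's inequality, this gives
$$\begin{aligned}\mathbb E\operatorname{Ent}_{\nu_T}F&\le\sum_x\mathbb E\Big[\Psi(F)-\Psi\big(\mathbb E[F\mid(\sigma_y)_{y\ne x},\mathcal F_T]\big)\Big]\\&\le\sum_x\mathbb E\Big[\Psi(F)-\Psi\big(\mathbb E[F\mid(\sigma_y)_{y\ne x}]\big)\Big]=\sum_x\mu[\operatorname{Ent}_xF].\end{aligned}$$
This proves (1.2). ∎

## 7. Proofs of Theorems 1 and 3

### Proof of Theorem 1

**Lower bound.** Put $\varepsilon=\beta_c-\beta+L^{-2}$. By (Q1) and (Q2), for $V\subset\Lambda_L$ and $0\le s\le\beta$,
$$\max_x\sum_yG^{\beta-s}(x,y)\le C\min\big\{(\beta_c-\beta+s)^{-1},L^2\big\}\le\frac{2C}{\varepsilon+s}.$$
Moreover $\frac74(d-2)>d$ when $d\ge5$. So (Q2) gives the second condition in (1.1) with $p=\frac74$, and Theorem 2 applies with $D=D(d)$.

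Every probability measure on $\{\pm1\}$ satisfies $\operatorname{Ent}f^2\le\frac12(f(1)-f(-1))^2$ [DS]. Therefore $\sum_x\mu[\operatorname{Ent}_xf^2]\le\mathcal E(f)$, and (1.2) gives $\gamma\ge c\varepsilon$.

**Upper bound.** Let $V=\Lambda_L$ and $h=0$. Linear test functions give $\lambda\le2/\|G^\beta\|$. The Griffiths and Lebowitz [L] inequalities give
$$0\le\partial_\beta G^\beta\le G^\beta JG^\beta\qquad\text{entrywise}.$$
Thus $\|\partial_\beta G^\beta\|\le\|G^\beta\|^2$, and the function $\beta\mapsto1/\|G^\beta\|$ is $1$-Lipschitz.

Testing $G^{\beta_c}$ against the indicator of $\Lambda_{\lfloor L/M\rfloor}$ and using (Q3) gives $\|G^{\beta_c}\|\ge cL^2$. For bounded $L$ this is trivial, since $\|G^{\beta_c}\|\ge1$. Hence $\lambda\le2(\beta_c-\beta)+CL^{-2}$. ∎

### Proof of Theorem 3

**The tree bound.** By Simon and Griffiths [SG], a finite-volume $\varphi^4$ measure in any field is a limit, with convergence of all moments, of the laws of block spins
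$$\sigma_x=q_N\sum_{i=1}^N\tau_{x,i},\qquad q_N=(12g_4)^{-1/4}N^{-3/4}.$$
Here $\tau$ is an Ising ferromagnet that is invariant under permutations within each block.

Apply (2.2) to $\tau$, with the vectors $q_N\theta_x$, $q_N\eta_x$ and $q_N\zeta_x$, constant on blocks. Let $G$ be the zero-field two-point function of the block spins. By permutation symmetry, at zero field,
$$\langle\tau_{y,j}\,(\zeta,\sigma)\rangle=\frac{(G\zeta)_y}{Nq_N},\qquad\sum_j\langle\tau_{x,i}\tau_{y,j}\rangle=\frac{N\,G_{xy}}{(Nq_N)^2}.$$
Also $\langle\sigma_x\rangle=Nq_N\langle\tau_{x,1}\rangle$ in any field that is constant on blocks. So (2.2) holds for the block spins with constant
$$24\,N^{1/2}(Nq_N)^{-2}=24\sqrt{12g_4}.$$
Letting $N\to\infty$ gives the same bound for $\varphi^4$, for every $g_2$.

**The entropy bound.** Let $\varepsilon=\beta_c-\beta+L^{-2}$ and define $\nu_{t,h}$ by (3.1). This is the $\varphi^4$ measure at inverse temperature $T-t$, with $g_2$ increased by $(t-\varepsilon)/2$. As in the proof of Theorem 1, (Q1) and (Q2) give (3.3) with $p=\frac74$. We choose $D\ge\beta_c+1\ge T$. The measure $\nu_{T,h}$ is a product measure, and by (Q1) its variances are bounded uniformly in $h$.

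These facts, (Q1) and (2.2) are the only properties of the model used in Sections 3–6. Unbounded spins cause no difficulty in the stochastic calculus, because $\Sigma_t$, $v_t$, $\Pi_{r,t}$ and the first two derivatives of $\varphi$ remain bounded. Thus (1.2) holds, with a constant depending on $d$, $g_4$ and $g_2$.

**Conclusion.** The conditional law of a single spin has density proportional to $e^{-g_4\sigma^4-g_2\sigma^2+b\sigma}$ for some $b\in\mathbb R$. Its potential is uniformly convex up to a bounded perturbation that does not depend on $b$. By the Bakry–Émery and Holley–Stroock criteria, it satisfies a log-Sobolev inequality uniformly in $b$. With (1.2), this gives $\gamma\ge c\varepsilon$.

For $V=\Lambda_L$ and $h=0$, the test function $\sum_x\sigma_x$ gives
$$\lambda\le|V|\Big/\sum_{x,y}G^\beta(x,y).$$
As $L\to\infty$, the right side tends to the inverse susceptibility, which is at most $C(\beta_c-\beta)$ by (Q2). ∎
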